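\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}_n}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rec}{X_n^{\rm rec}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Riesz transform commutators on diffusion spaces]{Weyl law and critical index of Riesz transform commutators on arbitrary diffusion spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=\nabla^*\nabla$ generate a symmetric diffusion with carr\'e du champ, and let $R=\nabla L^{-1/2}$. We assume no doubling condition, Poincar\'e inequality, curvature bound or kernel estimate. Where the gradient has rank at least $n\geq2$, we prove that the singular values of $[R,b]$ are bounded below, in Ces\`aro mean, by the Euclidean Weyl term taken with respect to an intrinsic volume. Where this volume is $\sigma$-finite, the exact Weyl law holds locally in measure for all Lipschitz symbols. Hence the Janson--Wolff cut-off occurs on every such space, and on metric spaces the weak Schatten class $S^{n,\infty}$ detects rectifiability. An on-diagonal heat kernel bound makes the Weyl law global. This covers compact noncollapsed RCD spaces and all complete manifolds of dimension at least three with a Sobolev inequality.
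\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
In the quantized calculus of Connes \cite{Co}, the commutator $[R,b]=Rb-bR$ with a Riesz transform replaces the differential of $b$. Its size is measured by its singular values $s_1\geq s_2\geq\cdots$, and one writes $T\in S^{p,q}$ if $(s_k(T))\in\ell^{p,q}$, with $S^p=S^{p,p}$. On $\R^n$, $n\geq2$, two facts single out the exponent $n$.

(1) For $p>n$, the condition $[R,b]\in S^p$ describes a Besov space. For $p\leq n$ it forces $b$ to be constant \cite{JW,RS}.

(2) One has $[R,b]\in S^{n,\infty}$ exactly when $\nabla b\in L^n$ \cite{CST,LMSZ}. In that case $k\,s_k([R,b])^n$ converges to a multiple of $\int|\nabla b|^n$ \cite{FSZ}.

Fan, Lacey, Li and Xiong \cite{FLLX} studied the Bessel operator on $(\R^n_+,x_n^{2a}dx)$. They found that the cut-off stays at $n$, although the doubling exponent of the measure is $n+2a$. The Weyl law in that setting was obtained in \cite{FLSZ}, and it involves Lebesgue measure in place of the Bessel measure. Hyt\"onen \cite{H1,H2} extended the Schatten class characterizations to singular integrals with pointwise kernel bounds on doubling spaces; his critical results require a Poincar\'e inequality. For such operators he also proved that the upper and lower limits of $k\,s_k^n$ are comparable \cite{H3}, and he noted that exact limits are known only in a short list of models. Upper bounds for related commutators of Dirichlet forms on fractals were given in \cite{CS}.

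\subsection{Our aim}
Every symmetric diffusion has a Riesz transform that is bounded on $L^2$, but in general nothing is known about its kernel. We ask what causes the cut-off, which measure enters the Weyl law, and when that law holds. We answer these questions for all diffusions with a carr\'e du champ. The cut-off is caused by the rank of the gradient, the measure is an intrinsic Riemannian volume, and locally the Weyl law holds exactly on the rectifiable part of the space.

\subsection{Statement of main results}

\begin{definition}
A \emph{diffusion space} consists of a $\sigma$-finite measure space $(X,\mu)$ with $L^2(X)$ separable, a separable real Hilbert space $H$, and a closed densely defined operator $\nabla:\F\subset L^2(X;\R)\to L^2(X;H)$ satisfying the chain rule: if $u\in\F^k$, and $\Phi\in C^1(\R^k)$ has bounded gradient and $\Phi(0)=0$, then $\Phi(u)\in\F$ and $\nabla\Phi(u)=\sum_j\partial_j\Phi(u)\nabla u_j$.

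It is \emph{metric} if $X$ is a complete separable metric space, $\mu$ is Borel and finite on bounded sets, and the Lipschitz functions of bounded support form a dense subspace of $\F$ on which $|\nabla u|\leq C\operatorname{Lip}(u)$.
\end{definition}

Every strongly local Dirichlet form with a carr\'e du champ arises in this way \cite{BH}. Infinitesimally Hilbertian metric measure spaces \cite{AGS} give metric examples. After complexifying, put $L=\nabla^*\nabla$ and $\Lambda=L^{1/2}$. The Riesz transform $R$ is the partial isometry in the polar decomposition $\nabla=R\Lambda$.

Fix an integer $n\geq2$. For $f\in\F^n$ let $J_f=|\nabla f_1\wedge\dots\wedge\nabla f_n|$, and let $X_n$ be the essential union of the sets $\{J_f>0\}$. This is the set where the rank of the gradient, or pointwise index \cite{Hi}, is at least $n$. For $A\subset X$, let $|f[A]|$ be the least Lebesgue measure of a Borel set that contains $f(x)$ for almost every $x\in A$.

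\begin{definition}
The \emph{$n$-volume} of a measurable set $E$ is
\[
\vol(E)=\sup\sum_i|f^i[A_i]|,
\]
where the supremum runs over finite disjoint families $A_i\subset E$ and maps $f^i\in\F^n$ with $0<J_{f^i}\leq1$ on $A_i$. We write $\rec$ for the largest subset of $X_n$, modulo null sets, on which $\vol$ is $\sigma$-finite.
\end{definition}

Since $A\mapsto|f[A]|$ is countably subadditive, $\vol$ is a measure. On a weighted Riemannian $n$-manifold it is the unweighted volume (Lemma \ref{area}). It is infinite on every subset of $X_n\setminus\rec$ of positive measure.

A \emph{Sobolev symbol} is a bounded real function that agrees with an element of $\F$ on each set of a countable cover of $X$. A \emph{Lipschitz symbol} is a function $b\in\F\cap L^\infty$ with $\nabla b\in L^\infty$. We put
\[
W(b,E)=c_n\int_E|\nabla b|^n\,d\!\vol,\qquad
c_n=\frac1{n(2\pi)^n}\int_{\mathbb S^{n-1}}(1-\omega_1^2)^{n/2}\,d\omega .
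\]

\begin{theorem}\label{main}
The following statements hold on every diffusion space.
\begin{enumerate}
\item[(i)] For every Sobolev symbol $b$ and every measurable set $E$,
\[
\liminf_{k\to\infty}\,k^{\frac1n-1}\sum_{j\leq k}s_j(1_E[R,b]1_E)\geq\frac n{n-1}\,W(b,E)^{1/n}.
\]
In particular, $\limsup_k k\,s_k(1_E[R,b]1_E)^n\geq W(b,E)$.
\item[(ii)] There are sets $Y_1\subset Y_2\subset\cdots$, whose union is $\rec$ up to a null set, such that for every Lipschitz symbol $b$ and every measurable $E\subset Y_m$,
\[
\lim_{k\to\infty}k\,s_k([R,b]1_E)^n=W(b,E)<\infty .
\]
\end{enumerate}
\end{theorem}

By (ii), the constant in (i) is sharp. The next theorem gives the cut-off and the geometric meaning of the endpoint. We call a set \emph{$n$-rectifiable} if it is covered, up to a $\mu$-null set, by countably many Lipschitz images of subsets of $\R^n$.

\begin{theorem}\label{cut}
{\rm(1)} Suppose $0<p<n$ and $0<q\leq\infty$, or $p=n$ and $0<q<\infty$. If $b$ is a Sobolev symbol and $[R,b]\in S^{p,q}$, then $\nabla b=0$ almost everywhere on $X_n$.

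{\rm(2)} On a metric diffusion space, the following are equivalent for a measurable set $A\subset X_n$:
\begin{enumerate}
\item[(a)] $A$ is $n$-rectifiable;
\item[(b)] up to a null set, $A$ is a countable union of sets $E$ such that $[R,b]1_E\in S^{n,\infty}$ for all Lipschitz symbols $b$;
\item[(c)] $A\subset\rec$ up to a null set.
\end{enumerate}
\end{theorem}

The localization in Theorem \ref{main}(ii) cannot be dropped in general (see the Appendix). It can be dropped under a bound on the diagonal of the heat kernel. This diagonal is $p_t=\sum_k|e^{-tL/2}u_k|^2$, where $(u_k)$ is any orthonormal basis of $L^2(X)$.

\begin{theorem}\label{global}
Let $X=X_n$ be a metric diffusion space. Assume one of the following:
\begin{enumerate}
\item[(A)] $X$ is bounded, and $\{t^{n/2}p_t\}_{0<t\leq1}$ is bounded in $L^1$ and uniformly integrable;
\item[(B)] $n\geq3$, and $\Theta=\sup_{t>0}t^{n/2}p_t$ is integrable on bounded sets.
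\end{enumerate}
Then, for every real Lipschitz function $b$ of bounded support,
\begin{equation}\label{weyl}
\lim_{k\to\infty}k\,s_k([R,b])^n=c_n\int_X|\nabla b|^n\,d\!\vol<\infty .
\end{equation}
In case {\rm(B)} we also have
\begin{equation}\label{cwikel}
\sup_k k\,s_k([R,b])^n\leq C_n\int_X|\nabla b|^n\,\Theta\,d\mu ,
\end{equation}
so \eqref{weyl} extends by continuity to the completion under $\|\nabla b\|_{L^n(\Theta\mu)}$.
\end{theorem}

\begin{remark}\rm
The Appendix applies these results to RCD spaces, to manifolds and to the Bessel operator. Unlike \cite{H1,H2}, we assume some a priori regularity of $b$. We also leave open the exact critical index on $X_n\setminus\rec$, where it may exceed the rank. For example, on the first Heisenberg group the rank is $2$ and the critical index is $4$ \cite{H1}.
\end{remark}

\subsection{Difficulties and our strategies}
The proofs cited above use a kernel or a pseudodifferential calculus, and we have neither.

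$\bullet$ We test $R$ on the waves $e^{i\lambda\xi\cdot f}$ with $f\in\F^n$. A truncation argument shows that $R$ always has a principal symbol on these waves (Lemma \ref{mod}). There are enough of them by the energy image density theorem of Eriksson-Bique and Murugan \cite{EM}, which rests on \cite{DR}. This gives the lower bound.

$\bullet$ For the upper bound we must show that the waves account for almost all of the spectrum. Where $f$ is essentially injective, we derive a Poincar\'e inequality from Allard's constancy lemma \cite{Al}. Bate and Weigt \cite{BW} used estimates of the same family to prove rectifiability of metric spaces with independent Alberti representations, and the geometric part of Theorem \ref{cut}(2) is close to their work.

$\bullet$ The Poincar\'e inequality alone loses a logarithm when frequencies are summed. We show that it improves by a power on functions of low frequency (Lemma \ref{improve}). The proof combines truncation with a dimension count in the spirit of \cite{CM}.

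\subsection{Notation and organization of the paper}
Section \ref{s2} fixes notation and develops the symbol calculus. Section \ref{s3} proves the Poincar\'e inequality and its improvement. Sections \ref{s4} and \ref{s5} prove the two parts of Theorem \ref{main}. Section \ref{s6} proves Theorems \ref{cut} and \ref{global}, and the Appendix contains examples.

\section{Notation and Preliminaries}\label{s2}

\subsection{Notation}
We write $|B|$ for Lebesgue measure, $D$ for the Euclidean gradient, and $\mathsf M$ for the centered maximal operator on $\R^n$. Put $\vec\Lambda=(\nabla\nabla^*)^{1/2}$ and $\Pi_\lambda=1_{[0,\lambda]}(\Lambda)$. Let $N(s;T)=\#\{k:s_k(T)>s\}$, so that
\[
N(s+t;S+T)\leq N(s;S)+N(t;T),\qquad N(s;T)\leq s^{-q}\|T\|_{S^q}^q .
\]
A family $(T_\lambda)$ is \emph{$\eps$-small} if $\limsup_{\lambda\to\infty}\lambda^{-n}N(\eps;T_\lambda)\leq\eps$. The sum of an $\eps$-small and an $\eps'$-small family is $(\eps+\eps')$-small.

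Let $\A=\F\cap L^\infty$. We use the following standard consequences of closedness and the chain rule \cite{BH}.
\begin{itemize}
\item The algebra $\A$ is dense in $\F$. If $\chi\in\A$, $f\in\F^k$ and $\phi\in C^1_b(\R^k)$, then $\chi\phi(f)\in\A$ and the Leibniz rule holds.
\item We have $\nabla u=0$ almost everywhere on $\{u=0\}$. Thus $\nabla b$ is well defined for Sobolev symbols.
\item There are $\chi_j\in\A$ with $0\leq\chi_j\leq1$ such that, at almost every point, $\chi_j=1$ for all large $j$.
\end{itemize}
Finally, $\theta_M$ denotes a smooth odd function with $\theta_M(s)=s$ on $[-M,M]$, $0\leq\theta_M'\leq1$ and $|\theta_M|\leq2M$.

\subsection{Charts and sheets}
A \emph{chart} is a pair $(A,f)$ such that $0<\mu(A)<\infty$, $f\in\F^n$, and $|f|$, $|\nabla f|$, $1/J_f$ are bounded on $A$. Countably many charts cover $X_n$ up to a null set.

\begin{lemma}\label{div}
Let $(A,f)$ be a chart, let $h$ be a bounded real function vanishing off $A$, and let $\eps>0$. There are $\chi\in\A$ with $0\leq\chi\leq1$, and nonnegative functions $Z\in L^2$ and $\kappa,e\in L^1$ with $\|e\|_1<\eps$, having the following property. If $v=\Phi(u)$ with $u\in\F$, $\Phi\in C^1_b(\R)$ and $0\leq\Phi\leq1$, then
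\[
Df_*(vh\mu)=\dv\M+m
\]
for measures satisfying $|\M|\leq f_*(e\mu)$ and $|m|\leq f_*\big((\kappa+\chi Z|\nabla v|)\mu\big)$.
\end{lemma}

\begin{proof}
Choose bounded vector fields $W_j$, vanishing off $A$, with $\langle\nabla f_i,W_j\rangle=\delta_{ij}h$. Approximate them in $L^2$ by real fields $Z_j$ in the domain of $\nabla^*$. Then choose $\chi$ so close to $1$ that the functions $e_{ij}=\delta_{ij}h-\chi\langle\nabla f_i,Z_j\rangle$ are small in $L^1$. Put $\kappa_j=\chi\nabla^*Z_j-\langle\nabla\chi,Z_j\rangle\in L^1$. For $\phi\in C_c^\infty(\R^n)$, pairing $\nabla(\chi v\phi(f))$ with $Z_j$ gives
\[
\int\partial_j\phi(f)\,vh\,d\mu=\sum_i\int\partial_i\phi(f)\,ve_{ij}\,d\mu+\int\phi(f)\big(v\kappa_j-\chi\langle\nabla v,Z_j\rangle\big)\,d\mu .
\]
Take $Z=\sum|Z_j|$, $\kappa=\sum|\kappa_j|$ and $e=\sum|e_{ij}|$.
\end{proof}

The next lemma is the theorem of \cite{EM}. We recall its proof in our setting.

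\begin{lemma}\label{eid}
If $J_f>0$ on $A$, then $f_*(\mu|_A)$ is absolutely continuous.
\end{lemma}

\begin{proof}
Otherwise there is a chart $(A,f)$ for which $\nu=f_*(\mu|_A)$ is singular. By Lemma \ref{div} with $h=1_A$ and $v=1$, the divergence of $\nu I-\M$ is a measure for some $\M$ of arbitrarily small mass. De Philippis and Rindler \cite{DR} proved that if the divergence of an $n\times n$ matrix measure is a measure, then its polar has rank less than $n$ almost everywhere on its singular part. So $I-d\M/d\nu$ is not invertible, $\nu$-almost everywhere. This forces $|\M|\geq\nu$, a contradiction.
\end{proof}

Let $\rho_A$ be the density of $f_*(\mu|_A)$, and let $f[A]=\{\rho_A>0\}$. This agrees with the notation $|f[A]|$. By Lemma \ref{eid}, $\vol$ and $\mu$ have the same null sets in $X_n$.

A chart $(A,f)$ is a \emph{sheet} if every measurable function $u$ on $A$ equals $\tilde u\circ f$ almost everywhere, for some function $\tilde u$ on $f[A]$.

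\begin{lemma}\label{split}
If a chart $(A,f)$ contains no sheet for $f$, then for each $k$ it splits into $2^k$ sets $A_i$ with $f[A_i]=f[A]$. In particular, $\vol(A)=\infty$.
\end{lemma}

\begin{proof}
It suffices to take $k=1$. Choose a maximal disjoint family of Borel sets $B\subset f[A]$ of positive measure such that $A\cap f^{-1}(B)$ splits into two sets with image $B$. Suppose the part $A'$ of $A$ not lying over these sets has positive measure. Since $A'$ is not a sheet, some $A''\subset A'$ is not of the form $A'\cap f^{-1}(B)$ modulo null sets. Then $f[A'']\cap f[A'\setminus A'']$ has positive measure and can be added to the family, a contradiction.
\end{proof}

\subsection{Principal symbols}

\begin{lemma}\label{mod}
Let $\varphi\in\F$, $v=\nabla\varphi$ and $U=e^{i\lambda\varphi}$, and let $\psi$ be bounded and continuous on $[0,\infty)$. Suppose $u\in L^2(X)$ vanishes on $\{v=0\}$, and $w\in L^2(X;H)$ is pointwise orthogonal to $v$. Then, in $L^2$ as $\lambda\to\infty$,
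\begin{gather*}
U^*\psi(\Lambda/\lambda)Uu\to\psi(|v|)u,\qquad U^*RUu\to iu\,v/|v|,\\
U^*\psi(\vec\Lambda/\lambda)Uw\to\psi(0)w .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\Gamma_\lambda$ be the graph of $\nabla_\lambda=\lambda^{-1}U^*\nabla U$, and let $\Gamma$ be the graph of multiplication by $iv$. For $u\in\A+i\A$ we have $\nabla_\lambda u=iuv+\lambda^{-1}\nabla u$. Such $u$ form a core for multiplication by $iv$. Hence every point of $\Gamma$ is a strong limit of points of $\Gamma_\lambda$.

Conversely, let $(u_\lambda,w_\lambda)\in\Gamma_\lambda$ converge weakly to $(u,w)$ along a sequence. Put $u^M_\lambda=U^*\theta_M(Uu_\lambda)$, where $\theta_M$ acts on real and imaginary parts, and put $w_\lambda^M=\nabla_\lambda u_\lambda^M$. Then $|u_\lambda^M|\leq\min(|u_\lambda|,4M)$ and $|w_\lambda^M|\leq|w_\lambda|$. The two pairs agree outside a set of measure at most $CM^{-2}$. For $\eta$ in the domain of $\nabla^*$,
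\[
\langle w^M_\lambda-iu^M_\lambda v,\eta\rangle=\lambda^{-1}\langle u_\lambda^M,\nabla^*\eta\rangle\to0 .
\]
So every weak limit point $(u^M,w^M)$ of the truncated pairs lies in $\Gamma$. As $M\to\infty$, these points converge weakly to $(u,w)$, because the exceptional sets have small measure. Thus $(u,w)\in\Gamma$.

These two facts imply that the orthogonal projections onto $\Gamma_\lambda$ converge weakly, and hence strongly, to the projection onto $\Gamma$. The projection onto the graph of a closed operator $T$ has $(1+T^*T)^{-1}$, $T(1+T^*T)^{-1}$ and $1-(1+TT^*)^{-1}$ among its entries. Strong resolvent convergence gives the first and third limits. The second follows by applying $R\,\Lambda(\lambda^2+L)^{-1}=\nabla(\lambda^2+L)^{-1}$, since the range of $|v|(1+|v|^2)^{-1}$ is dense in $L^2(\{v\neq0\})$.
\end{proof}

\begin{lemma}\label{formula}
Let $b$ be a Lipschitz symbol, and let $Vu=u\nabla b$. For $u\perp\ker L$,
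\[
[R,b]u=\int_0^\infty e^{-t\vec\Lambda}(V+RV^*R)e^{-t\Lambda}u\,dt .
\]
In particular, $\|[R,b](1-\Pi_\lambda)\|\leq2\|\nabla b\|_\infty/\lambda$.
\end{lemma}

\begin{proof}
Multiplication by $b$ preserves the domains of $\nabla$ and $\nabla^*$, with $[\nabla,b]=V$ and $[b,\nabla^*]=V^*$. We have $\nabla=R\Lambda=\vec\Lambda R$, $\Lambda=\nabla^*R$ and $\vec\Lambda=R\nabla^*$. So $T=[R,b]$ satisfies, on the domain of $\Lambda$,
\[
\vec\Lambda T+T\Lambda=[\nabla,b]+R[b,\nabla^*]R=V+RV^*R .
\]
Now integrate the derivative of $e^{-t\vec\Lambda}Te^{-t\Lambda}u$, which gives the formula as an improper integral.
\end{proof}

For a chart $(A,f)$ and $\xi\neq0$, put $v=\xi\cdot\nabla f$ and
\[
a_0(x,\xi)=\frac1{|v|}\Big(\nabla b-\frac{\langle\nabla b,v\rangle}{|v|^2}v\Big).
\]
The linear map $\xi\mapsto v$ has Jacobian $J_f$. Polar coordinates in its range give
\begin{equation}\label{phase}
(2\pi)^{-n}\,|\{\xi:|a_0(x,\xi)|>s\}|\geq c_n\,s^{-n}|\nabla b|^n/J_f ,
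\end{equation}
with equality if $\nabla b$ lies in the span of the $\nabla f_j$.

\subsection{A Szeg\H o-type lemma}
For a chart $(A,f)$, let $g=1_A\,\rho_A(f)^{-1/2}\in L^2(X)$ and
\[
I_\lambda\psi=g\cdot(\mathfrak F_\lambda\psi)\circ f,\qquad
\mathfrak F_\lambda\psi(y)=\Big(\frac\lambda{2\pi}\Big)^{n/2}\int e^{i\lambda\xi\cdot y}\psi(\xi)\,d\xi .
\]
Then $I_\lambda:L^2(\R^n)\to L^2(X)$ is a partial isometry. On a sheet, $I_\lambda I_\lambda^*=1_A$.

\begin{lemma}\label{szego}
Let $K\subset\R^n$ be compact, and let $T_\lambda:L^2(X)\to L^2(X;H)$ be uniformly bounded. Suppose that for almost every $\xi\in K$,
\[
e^{-i\lambda\xi\cdot f}\,T_\lambda\, e^{i\lambda\xi\cdot f}g\to a(\cdot,\xi)g\quad\text{in }L^2,
\]
where $a$ is bounded. Define $\bar a\geq0$ on $\R^n\times K$ by $\bar a(y,\xi)^2dy=f_*(|a(\cdot,\xi)|^2g^2\mu)$. Then there are operators $O_\lambda$ with range in $L^2(A;H)$ such that $\|T_\lambda I_\lambda1_K-O_\lambda\|_{S^2}^2=o(\lambda^n)$. For $s>0$, all limit points of $(2\pi/\lambda)^nN(s;O_\lambda)$ and of $(2\pi/\lambda)^nN(s;T_\lambda I_\lambda1_K)$ lie between $|\{\bar a>s\}|$ and $|\{\bar a\geq s\}|$.
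\end{lemma}

\begin{proof}
Let $O_\lambda$ have kernel $(\lambda/2\pi)^{n/2}e^{i\lambda\xi\cdot f(x)}a(x,\xi)g(x)1_K(\xi)$. The $S^2$ estimate follows from dominated convergence in $\xi$.

By Lemma \ref{eid} and spectral multiplicity theory, there is an isometry $L^2(A;H)\to L^2(\R^n;\ell^2)$ that carries multiplication by $\phi(f)$ to multiplication by $\phi$. It carries $O_\lambda$ to the operator $O_\lambda(\alpha)$ with kernel $(\lambda/2\pi)^{n/2}e^{i\lambda\xi\cdot y}\alpha(y,\xi)$, where $\alpha\in L^2(\R^{2n};\ell^2)$ and $|\alpha|=\bar a$.

First let $\alpha\in C_c^\infty(\R^{2n};\mathbb C^l)$. The semiclassical calculus \cite{Zw} shows that $O_\lambda(\alpha)$ is uniformly bounded and that
\[
(2\pi/\lambda)^n\operatorname{Tr}|O_\lambda(\alpha)|^{2k}\to\int|\alpha|^{2k},\qquad k\geq1 .
\]
Polynomial approximation gives the claim for such $\alpha$. The general case follows by approximation in $L^2$, since $\|O_\lambda(\alpha)\|_{S^2}^2=(\lambda/2\pi)^n\|\alpha\|_2^2$.
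\end{proof}

On a sheet, $\bar a(f(x),\xi)=|a(x,\xi)|$. On any chart, $\bar a(\cdot,\xi)\geq\operatorname{ess\,inf}_A|a(\cdot,\xi)|$ on $f[A]$.

\section{A self-improving Poincar\'e inequality}\label{s3}
\setcounter{equation}{0}

We begin with a version of Allard's lemma \cite{Al}.

\begin{lemma}\label{allard}
There is $\eps_0=\eps_0(n)>0$ with the following property. Suppose that $0\leq w\leq1$ and $Dw=\dv\M+m$ on a ball $B$ of radius $r$. If $\{w=0\}$ and $\{w=1\}$ both have measure at least $2^{-n-2}|B|$, then $|\M|(B)+r|m|(B)>\eps_0|B|$.
\end{lemma}

\begin{proof}
We may take $r=1$. Suppose that $w_k$ are counterexamples with $\M_k,m_k\to0$ in mass. For $\zeta\in C_c^\infty(B)$ we have $D(\zeta w_k)=\dv(\zeta\M_k)+m_k'$, where $m'_k$ has bounded mass. Mollify this identity at a scale so fine that $\zeta w_k$ changes by $o(1)$ in $L^1$. For the mollified objects,
\[
\zeta w_k=\Delta^{-1}\dv\dv(\zeta\M_k)+\Delta^{-1}\dv m_k' .
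\]
The first term tends to zero in measure, by the weak $(1,1)$ inequality for singular integrals. The second is precompact in $L^1_{\rm loc}$, since $\Delta^{-1}\dv$ has a locally integrable kernel. So a subsequence of $w_k$ converges in $L^1(B)$. Its limit has zero gradient and is therefore constant, which contradicts the hypothesis on the level sets.
\end{proof}

\begin{lemma}\label{poincare}
Up to a null set, each sheet $(S,f)$ is a countable union of sets $S\cap f^{-1}(G')$ with the following properties. The density $\rho_S$ is bounded above and below on $G'$. There are $r_0,C>0$ and $\chi\in\A$ with $0\leq\chi\leq1$ such that every $u\in\F$ satisfies
\begin{equation}\label{haj}
|\tilde u(y)-\tilde u(y')|\leq|y-y'|\,(g_u(y)+g_u(y'))
\end{equation}
for $y,y'\in G'$ outside a null set with $|y-y'|\leq r_0$. Here $\|g_u\|_{L^2(G')}\leq C\|\chi\nabla u\|_2$ and $\|g_u\|_{L^\infty(G')}\leq C\|\nabla u\|_\infty$.
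\end{lemma}

\begin{proof}
After splitting $S$, we may assume that $\rho_S$ is bounded above and below on $F=f[S]$. Apply Lemma \ref{div} with $h=1_S/\rho_S(f)$, and let $\sigma=(\kappa+\chi^2+Z^2)\mu$. Let $G'$ be the set of $y\in F$ such that
\[
\mathsf Mf_*(e\mu)(y)\leq\eps_0/3,\qquad \mathsf Mf_*\sigma(y)\leq K,
\]
and $|B(y,r)\cap F|\geq|B(y,r)|/2$ for $r\leq2r_0$. Choose $\|e\|_1$ small, then $K$ large, and then $r_0\leq\eps_0/(6K)$ small. The maximal theorem and Lebesgue's density theorem make $|F\setminus G'|$ as small as we wish.

Put $g=\mathsf Mf_*(\chi Z|\nabla u|\mu)$. Let $y\in G'$, $r\leq2r_0$ and $B=B(y,r)$. Suppose that $\alpha<\beta$, and that $\{\tilde u\leq\alpha\}$ and $\{\tilde u\geq\beta\}$ both meet $B\cap F$ in measure at least $2^{-n-2}|B|$. Take $\Phi$ equal to $0$ below $\alpha$ and to $1$ above $\beta$, with $0\leq\Phi'\leq2/(\beta-\alpha)$. Lemmas \ref{div} and \ref{allard}, applied to $w=\Phi(\tilde u)1_F$, give
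\[
\eps_0<\frac{\eps_0}3+rK+\frac{2rg(y)}{\beta-\alpha},\qquad\text{so}\qquad\beta-\alpha\leq\frac{6rg(y)}{\eps_0} .
\]
Let $\operatorname{med}(y,r)$ be a median of $\tilde u$ on $B(y,r)\cap F$. The last inequality shows that
\[
|\operatorname{med}(y,r)-\operatorname{med}(y',r/2)|\leq Crg(y)\qquad(y,y'\in G',\ |y-y'|\leq r/2).
\]
Taking $y'=y$ and summing over dyadic radii gives $|\tilde u(y)-\operatorname{med}(y,r)|\leq Crg(y)$ at points of approximate continuity. Taking $r=2|y-y'|$ then gives \eqref{haj} with $g_u=Cg$.

The $L^\infty$ bound follows from $\chi Z\leq\chi^2+Z^2$. Next, the map $\psi\mapsto1_{G'}\mathsf Mf_*(|\psi|Z^2\mu)$ is of weak type $(1,1)$ and of type $(\infty,\infty)$ from the measure $Z^2\mu$ to Lebesgue measure. By Marcinkiewicz's theorem it is of type $(2,2)$. Take $\psi=\chi|\nabla u|/Z$ on $\{Z>0\}$ to obtain the $L^2$ bound.
\end{proof}

\begin{lemma}\label{area}
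On a sheet $(S,f)$, every gradient lies almost everywhere in the span of the $\nabla f_j$, and
\[
\vol(E)=\int_{f[E]}\frac{dy}{\tilde J_f(y)}\qquad(E\subset S).
\]
Up to a null set, $\rec$ is a countable union of sheets.
\end{lemma}

\begin{proof}
Let $\varphi\in\F^n$. By \eqref{haj} and the Lusin property of Lipschitz functions, $S$ is almost covered by countably many sets on which $\varphi=\Phi(f)$ with $\Phi\in C^1_b$. There $\nabla\varphi=D\Phi(f)\nabla f$, which proves the first assertion, and $J_\varphi=|\det D\Phi(f)|J_f$. If $J_\varphi\leq1$ on $A\subset S$, the area formula gives $|\varphi[A]|\leq\int_{f[A]}\tilde J_f^{-1}$. Disjoint subsets of a sheet have essentially disjoint images, so $\vol(E)\leq\int_{f[E]}\tilde J_f^{-1}$. For the reverse inequality, use constant multiples of $f$ on sets where $J_f$ is almost constant.

Thus sheets have finite volume. By Lemma \ref{split}, every subset of $\rec$ of positive measure contains a sheet. The last assertion follows by exhaustion.
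\end{proof}

Take $G'$ as in Lemma \ref{poincare} and $0<r_1\leq r_0/\sqrt n$. Suppose that $G\subset G'$ and that
\begin{equation}\label{dense}
|Q\cap G'|\geq|Q|/2\quad\text{for all dyadic cubes $Q$ of side at most $r_1$ that meet $G$.}
\end{equation}
Then we call $E=S\cap f^{-1}(G)$ a \emph{regular piece}. Measurable subsets of regular pieces are regular. By the dyadic density theorem and Lemma \ref{area}, $\rec$ is a countable disjoint union of regular pieces, up to a null set.

Let $c_Q(u)$ be the mean of $\tilde u$ over $Q\cap G'$. Put $\E_r\tilde u=\sum_Qc_Q(u)1_Q$, the sum being over dyadic cubes of side $r$. For dyadic $r\leq r_1$, \eqref{haj} gives
\begin{equation}\label{P}
\|\tilde u-\E_r\tilde u\|_{L^2(G')}\leq Cr\|\chi\nabla u\|_2 .
\end{equation}
This bounds $s_k(\Pi_\lambda1_E)$ by $C\lambda k^{-1/n}$. The next lemma improves the exponent.

\begin{lemma}\label{improve}
Let $E$ be a regular piece and $\gamma=2/(n+4)$. For $\lambda\geq1$ and $k\geq1$,
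\[
s_k(\Pi_\lambda1_E)\leq C(\lambda k^{-1/n})^{1+\gamma}.
\]
Hence $\|\Pi_\lambda1_E\|_{S^q}\leq C\lambda^{n/q}$ for $q=n/(1+\gamma/2)\in(1,n)$.
\end{lemma}

\begin{proof}
Let $r\leq r_1$ be dyadic with $\tau=r\lambda\leq1$. Let $k\approx r^{-n}$ be an integer that bounds the number of dyadic cubes of side $r$ meeting $G'$. We show that each real $3k$-dimensional subspace of the range of $\Pi_\lambda$ contains a unit vector $u$ with $\|\tilde u\|_{L^2(G)}\leq C\tau^{1+\gamma}$. By the max-min principle and the bound $s_k\leq1$, this proves the lemma.

Impose the conditions that $\tilde u$ has integral zero on $Q\cap G$ and on $Q\cap G'$ for all cubes $Q$ of side $r$. They leave a subspace $\mathcal W$ of dimension at least $k$. By \eqref{P}, its unit vectors satisfy $\|\tilde u\|_{L^2(G')}\leq C\tau$.

Let $\delta\leq1$ be dyadic, and consider the functionals $c_Q$ for the cubes of side $\delta r$ that meet $G$. We can choose a unit vector $u\in\mathcal W$ such that either all $c_Q(u)$ vanish, or at least $k$ of them have maximal modulus. Indeed, if the functionals have no common kernel in $\mathcal W$, normalize a vertex of the polytope $\{\max_Q|c_Q|\leq1\}$. By \eqref{dense}, $k(\delta r)^n\max_Q|c_Q(u)|^2\leq C\tau^2$. Therefore
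\[
\max_Q|c_Q(u)|\leq M:=C\tau\delta^{-n/2}.
\]
Since $|s-\theta_M(s)|\leq|s-c|$ whenever $|c|\leq M$, \eqref{P} at scale $\delta r$ gives
\[
\|\tilde u-\theta_M(\tilde u)\|_{L^2(G)}\leq C\delta\tau .
\]
The truncated function has small energy. Since $\|\nabla u\|_2\leq\lambda$ and $\|Lu\|_2\leq\lambda^2$,
\begin{align*}
\|\chi\nabla\theta_M(u)\|_2^2&\leq\int\chi\,\theta_M'(u)|\nabla u|^2d\mu\\
&=\int\theta_M(u)\big(\chi Lu-\langle\nabla\chi,\nabla u\rangle\big)d\mu\leq CM\lambda^2 .
\end{align*}
Finally, $\tilde u$ is orthogonal to $\E_r\theta_M(\tilde u)$ in $L^2(G)$. Applying \eqref{P} to $\theta_M(u)$, we obtain
\[
\|\tilde u\|_{L^2(G)}\leq\|\tilde u-\E_r\theta_M(\tilde u)\|_{L^2(G)}\leq C\tau\big(\delta+\tau^{1/2}\delta^{-n/4}\big).
\]
Take $\delta\approx\tau^\gamma$.
\end{proof}

\begin{lemma}\label{tight}
Let $I_\lambda$ be associated with a regular piece $(E,f)$, and let $c,\eps>0$. If $M$ is large, then the family $\Pi_{c\lambda}I_\lambda1_{\{|\xi|>M\}}$ is $\eps$-small.
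\end{lemma}

\begin{proof}
We work with the adjoint. We have $I_\lambda^*u=\mathfrak F_\lambda^*(w\tilde u)$, where $w=\rho_S^{1/2}1_G$ is bounded. Fix $\eta>0$ and take a dyadic $r\approx\eta/\lambda$. By \eqref{P}, replacing $\tilde u$ by $\E_r\tilde u$ changes $I_\lambda^*\Pi_{c\lambda}$ by at most $C\eta$ in norm. By \eqref{dense}, $c_Q$ has norm at most $Cr^{-n/2}$ when $Q$ meets $G$, and different $c_Q$ have disjoint supports. So the square of the $S^2$ norm of $u\mapsto1_{\{|\xi|>M\}}\mathfrak F_\lambda^*(w\E_r\tilde u)$ is at most
\begin{multline*}
Cr^{-n}\sum_Q\|1_{\{|\xi|>M\}}\mathfrak F_\lambda^*(w1_Q)\|_2^2\\
\leq Cr^{-n}\Big(\|w-w_r\|_2^2+\|w\|_2^2\int_{|z|>M\lambda r}|\widehat{1_{[0,1]^n}}(z)|^2dz\Big),
\end{multline*}
where $w_r$ is the dyadic average of $w$ at scale $r$. Since $\|w-w_r\|_2\to0$, it suffices to choose $\eta$ small and then $M$ large.
\end{proof}

\section{Proof of Theorem \ref{main}: exact asymptotics}\label{s4}
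\setcounter{equation}{0}

Write $\rec$ as a disjoint union of a sequence of regular pieces, and let $Y_m$ be the union of the first $m$. A set $E\subset Y_m$ is then a finite disjoint union of regular pieces $(E_i,f^i)$. It has finite volume by Lemma \ref{area}.

Let $b$ be a Lipschitz symbol, $T=[R,b]$ and $\eps>0$. For $0<\delta<1$, choose a continuous function $0\leq\phi\leq1$ that equals $1$ on $[\delta,1/\delta]$ and is supported in $[\delta/2,2/\delta]$. Put $T_\lambda=\lambda T\phi(\Lambda/\lambda)$. By Lemma \ref{formula}, $\|T_\lambda\|\leq C/\delta$.

{\bf Step 1.} {\it For all small $\delta$, the family $(\lambda T-T_\lambda)1_E$ is $\eps$-small.}

The part coming from $\Lambda>\lambda/\delta$ has norm at most $C\delta$, by Lemma \ref{formula}. Split the part coming from $\Lambda\leq\delta\lambda$ dyadically. By Lemmas \ref{formula} and \ref{improve}, for $\lambda\geq1/\delta$ its $S^q$ norm is at most
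\begin{equation}\label{low}
\lambda\|T\|\,\|\Pi_11_E\|_{S^q}+C\lambda\sum_{1\leq2^j\leq\delta\lambda}2^{-j}\|\Pi_{2^{j+1}}1_E\|_{S^q}\leq C\lambda(\delta\lambda)^{n/q-1}.
\end{equation}
The $q$th power of the right side is $C\delta^{n-q}\lambda^n$, and $q<n$. This proves Step 1.

{\bf Step 2.} {\it On each piece, $T_\lambda$ satisfies the hypothesis of Lemma \ref{szego} with $a=\phi(|v|)a_0$.}

By Lemma \ref{formula},
\[
T_\lambda=\int_0^\infty e^{-t\vec\Lambda/\lambda}(V+RV^*R)\,e^{-t\Lambda/\lambda}\phi(\Lambda/\lambda)\,dt ,
\]
and the integrand has norm at most $Ce^{-t\delta/2}$. Conjugate by $e^{i\lambda\xi\cdot f^i}$, which commutes with $V$, and apply Lemma \ref{mod} to the factors from right to left. The function $g$ first becomes $g'=e^{-t|v|}\phi(|v|)g$. Then $V+RV^*R$ turns $g'$ into
\[
g'\big(\nabla b-\langle\nabla b,v\rangle v/|v|^2\big).
\]
This field is orthogonal to $v$, so the last factor leaves it unchanged in the limit. Integration in $t$ proves Step 2.

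{\bf Step 3.} {\it Counting singular values.}

The row $\mathbf I_\lambda=(I_\lambda^i)_i$ satisfies $\mathbf I_\lambda\mathbf I_\lambda^*=1_E$. So $\lambda T1_E$ and $\lambda T\mathbf I_\lambda$ have the same singular values. Let $K$ be a large ball, outside which the symbols of Step 2 vanish. Using in turn Step 1, Lemma \ref{tight} with $c=2/\delta$, and Lemma \ref{szego}, we replace $\lambda T\mathbf I_\lambda$ by
\[
T_\lambda\mathbf I_\lambda,\qquad (T_\lambda I^i_\lambda1_K)_i,\qquad (O^i_\lambda)_i .
\]
Each replacement makes an $\eps$-small error. The operators $O_\lambda^i$ have orthogonal ranges, so their counting functions add.

Now apply Lemma \ref{szego}, and let $\delta\to0$ and $\eps\to0$. By Lemma \ref{area}, equality holds in \eqref{phase}, and the right side of \eqref{phase} is continuous in $s$. Therefore
\[
\lim_{\lambda\to\infty}\lambda^{-n}N(1/\lambda;T1_E)=c_n\sum_i\int_{f^i[E_i]}\frac{\widetilde{|\nabla b|}^{\,n}}{\tilde J_{f^i}}\,dy=W(b,E).
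\]
This is equivalent to Theorem \ref{main}(ii).\qed

\section{Proof of Theorem \ref{main}: lower bound}\label{s5}
\setcounter{equation}{0}

For a bounded operator $T$, put
\[
\Sigma(T)=\sum_k(s_k(T)-1)_+=\int_1^\infty N(s;T)\,ds=\sup_{k\geq0}\Big(\sum_{j\leq k}s_j(T)-k\Big).
\]
The last expression shows that $\Sigma$ is convex and unitarily invariant. It also shows that $\Sigma$ does not increase under compression or under passage to a block diagonal. Hence the set function
\[
\Psi(A)=\liminf_{\lambda\to\infty}\lambda^{-n}\,\Sigma(\lambda1_A[R,b]1_A)
\]
is monotone and countably superadditive.

\begin{lemma}\label{lower}
If $f\in\F^n$, and $0<J_f\leq1$ and $|\nabla b|\geq\beta>0$ on $A$, then
\[
\Psi(A)\geq\frac{c_n}{n-1}\,\beta^n|f[A]| .
\]
\end{lemma}

\begin{proof}
Fix $\eps>0$. Since $\Psi$ is superadditive and $|f[\cdot]|$ is subadditive, it suffices to prove the estimate, with a factor $1-\eps$, on each set of a countable partition of $A$.

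For $h>0$, with $v=\xi\cdot\nabla f$, put
\[
a_h=\frac ih\Big(\frac{v+h\nabla b}{|v+h\nabla b|}-\frac v{|v|}\Big).
\]
The norms $|a_h|$ and $|a_0|$ depend only on $\xi$ and on the Gram matrix of $(\nabla f_1,\dots,\nabla f_n,\nabla b)$. At any Gram matrix that occurs on $A$, \eqref{phase} gives
\[
(2\pi)^{-n}\int(|a_0|-1)_+\,d\xi\geq\frac{c_n\beta^n}{n-1}.
\]
Also $|a_h|\to|a_0|$ as $h\to0$, locally uniformly in $\xi\neq0$ and in the Gram matrix. So this matrix has a neighborhood $\mathcal U$, with a compact set $K\not\ni0$ and a number $h>0$, such that $v+h\nabla b\neq0$ on $K\times\mathcal U$ and
\begin{equation}\label{freeze}
(2\pi)^{-n}\int_K\big(\inf_{\mathcal U}|a_h|-1\big)_+d\xi\geq(1-\eps)\frac{c_n\beta^n}{n-1}.
\end{equation}
Countably many such neighborhoods suffice. After partitioning, we may therefore assume that $(A,f)$ is a chart, that the Gram matrix stays in one $\mathcal U$, and that $b=b'$ on $A$ for some $b'\in\F$. Let
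\begin{align*}
T_\lambda&=\frac1h\,1_A\big(e^{-ih\lambda b}Re^{ih\lambda b}-R\big)1_A\\
&=\frac i{h\lambda}\int_0^{h\lambda}e^{-itb}\,\lambda1_A[R,b]1_A\,e^{itb}\,dt .
\end{align*}
By convexity, $\Sigma(T_\lambda)\leq\Sigma(\lambda1_A[R,b]1_A)$. The operator $T_\lambda$ has norm at most $2/h$ and does not change if $b$ is replaced by $b'$. Lemma \ref{mod}, with $\varphi=\xi\cdot f+hb'$ and with $\varphi=\xi\cdot f$, shows that $T_\lambda$ satisfies the hypothesis of Lemma \ref{szego} with $a=a_h$. By that lemma and Fatou's lemma,
\[
\Psi(A)\geq(2\pi)^{-n}\iint(\bar a-1)_+\,dy\,d\xi\geq(2\pi)^{-n}|f[A]|\int_K\big(\inf_{\mathcal U}|a_h|-1\big)_+d\xi .
\]
Now use \eqref{freeze}.
\end{proof}

By the definition of $\vol$, Lemma \ref{lower} gives $\Psi(A)\geq c_n\beta^n\vol(A)/(n-1)$ whenever $|\nabla b|\geq\beta$ on $A$. Approximating $|\nabla b|$ from below by simple functions, we get $\Psi(E)\geq W(b,E)/(n-1)$.

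Write $s_j=s_j(1_E[R,b]1_E)$, and let $0<W'<W(b,E)$. Then $\Psi(E)>0$, so all $s_j$ are positive. We may assume that $s_j\to0$, since otherwise (i) is trivial. Taking $\lambda=1/s_k$ in the definition of $\Psi$, we find for large $k$ that
\[
\sum_{j\leq k}s_j=ks_k+\sum_j(s_j-s_k)_+\geq ks_k+\frac{W's_k^{1-n}}{n-1}\geq\frac n{n-1}\,W'^{1/n}k^{1-1/n}.
\]
The last step is minimization in $s_k$. This proves Theorem \ref{main}(i).\qed

\section{Cut-off and global asymptotics: Proof of Theorems \ref{cut} and \ref{global}}\label{s6}
\setcounter{equation}{0}

\subsection{Proof of Theorem \ref{cut}}
In part (1) we have $k\,s_k([R,b])^n\to0$. So $W(b,X)=0$ by Theorem \ref{main}(i). Since $\vol$ and $\mu$ have the same null sets in $X_n$, the conclusion follows.

In part (2), Theorem \ref{main}(ii) shows that (c) implies (b). Assume (b), and choose Lipschitz symbols $b_k$ dense in $\F$. The sets $\{\nabla b_k\neq0\}$ almost cover $X_n$, and $W(b_k,E)<\infty$ by Theorem \ref{main}(i). This gives (c).

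Assume (c). Let $(x_k)$ be dense in $X$. On a regular piece, apply \eqref{haj} to the functions $(1-\operatorname{dist}(\cdot,x_k))_+$ and take the supremum over $k$. Outside a null set we get
\[
\min(1,\operatorname{dist}(x,x'))\leq C|f(x)-f(x')|\quad\text{if }|f(x)-f(x')|\leq r_0 .
\]
So $f$ has a Lipschitz inverse over each small cube, which gives (a).

Finally, suppose that (a) holds and (c) fails. Then $A\setminus\rec$ contains a Borel chart $(A',f)$ with $f$ Lipschitz and with finite Hausdorff measure $\mathcal H^n(A')$. This chart contains no sheet. Lemma \ref{split} gives
\[
2^k|f[A']|=\sum_i|f[A_i]|\leq C\sum_i\mathcal H^n(A_i)\leq C\,\mathcal H^n(A')
\]
for all $k$. This contradicts $|f[A']|>0$.\qed

\subsection{Proof of Theorem \ref{global}}
Let $T=[R,b]$. The spectral theorem gives, for measurable $h$,
\begin{equation}\label{hs}
\|h\Pi_\lambda\|_{S^2}^2\leq C\int|h|^2\,p_{\lambda^{-2}}\,d\mu .
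\end{equation}
In case (B) it follows that $\ker L=0$ and, by dyadic summation, that
\begin{equation}\label{hs2}
\|h\Lambda^{-1}\Pi_\lambda\|_{S^2}^2\leq C_n\lambda^{n-2}\int|h|^2\,\Theta\,d\mu .
\end{equation}

{\bf Bounded sets.} Fix a bounded set $B$. For $A\subset B$, put
\[
\eta(A)=\sup_{\lambda\geq1}\lambda^{-n}\|\Pi_\lambda1_A\|_{S^2}^2 .
\]
By \eqref{hs}, $\eta(A)$ is finite and tends to $0$ as $\mu(A)\to0$. Split $\lambda T1_A$ into three parts by inserting spectral projections of $\Lambda$ before $1_A$, and use Lemma \ref{formula}.
\begin{itemize}
\item The part with $\Lambda>\lambda/\delta$ has norm at most $C\delta$.
\item The part with $\delta\lambda<\Lambda\leq\lambda/\delta$ has squared $S^2$ norm at most $C\delta^{-n-2}\eta(A)\lambda^n$.
\item The part with $\Lambda\leq\delta\lambda$ has rank at most $C(\delta\lambda)^n$ in case (A). In case (B), its squared $S^2$ norm is at most $C\delta^{n-2}\lambda^n$, by the sum \eqref{low} with $q=2$.
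\end{itemize}
Hence $T1_B\in S^{n,\infty}$, and $\lambda T1_A$ is $\eps$-small when $\mu(A)$ is small enough. The first conclusion holds for all Lipschitz symbols, so $X=\rec$ by Theorem \ref{cut}(2). Thus $\mu(B\setminus Y_m)\to0$. Applying Theorem \ref{main}(ii) to $B\cap Y_m$ and letting $m\to\infty$, we obtain
\begin{equation}\label{bdd}
\lim_k k\,s_k(T1_B)^n=W(b,B)<\infty .
\end{equation}
In case (A), take $B=X$ to get \eqref{weyl}.

{\bf The tail in case (B).} Let $\zeta=(1-\operatorname{dist}(\cdot,\operatorname{supp}b))_+$ and $B=\{\zeta>0\}$. We claim that $T1_{X\setminus B}=-bR1_{X\setminus B}$ lies in $S^{5/2}$. Since $n\geq3$, this and \eqref{bdd} give \eqref{weyl}.

For $u$ in the domain of $L$, testing $Lu$ against $b^2u$ gives
\[
\|b\nabla u\|_2^2\leq2\|bLu\|_2\|bu\|_2+4\|Vu\|_2^2 .
\]
Sum this over $u=\Lambda^{-1}u_k$, where $(u_k)$ is an orthonormal basis of the range of $\Pi_\lambda$ contained in the domain of $\Lambda^{-1}$. By \eqref{hs} and \eqref{hs2}, we get $\|bR\Pi_\lambda\|_{S^2}^2\leq C\lambda^n$ for $\lambda\geq1$.

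Write $R=\sum_{j\geq0}R_j$, where $R_0=R_0\Pi_2$ and $R_j=R\psi(2^{-j}\Lambda)$ for $j\geq1$, with $\psi$ smooth, odd and supported in $\{1/2\leq|s|\leq2\}$. For $j\geq1$, $R_j$ is an entry of $\psi(2^{-j}\mathcal D)$, where
\[
\mathcal D=\begin{pmatrix}0&\nabla^*\\ \nabla&0\end{pmatrix}.
\]
The operator $[\mathcal D,\zeta]$ is bounded and commutes with $\zeta$. By Duhamel's formula, the $l$-fold commutator $\operatorname{ad}_\zeta^le^{is\mathcal D}$ has norm at most $(C|s|)^l$. Fourier inversion then gives
\[
\|bR_j1_{X\setminus B}\|=\|b\,(\operatorname{ad}_\zeta^lR_j)\,1_{X\setminus B}\|\leq C_l2^{-jl}.
\]
Interpolating with $\|bR_j\|_{S^2}\leq C2^{jn/2}$ shows that the $S^{5/2}$ norms are summable. This proves the claim.

{\bf The uniform estimate.} We first bound $P=V\Lambda^{-1}$ by Rumin's method, following Frank \cite{Fr}. Let $u_1,\dots,u_k$ be orthonormal vectors in the domain of $\Lambda^{-1}$, and put $\varrho=\sum_j|\Lambda^{-1}u_j|^2$. By \eqref{hs2}, $\sum_j|\Pi_\lambda\Lambda^{-1}u_j|^2\leq C_n\lambda^{n-2}\Theta$ almost everywhere. So $\sum_j|(1-\Pi_\lambda)\Lambda^{-1}u_j|^2\geq\varrho/4$ wherever $C_n\lambda^{n-2}\Theta\leq\varrho/4$. Hence
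\[
k=\int_0^\infty2\lambda\sum_j\|(1-\Pi_\lambda)\Lambda^{-1}u_j\|_2^2\,d\lambda\geq C_n^{-1}\int\varrho^{\frac n{n-2}}\Theta^{-\frac2{n-2}}\,d\mu .
\]
H\"older's inequality gives
\[
\sum_j\|Pu_j\|_2^2=\int|\nabla b|^2\varrho\,d\mu\leq C_nk^{1-2/n}\|\nabla b\|_{L^n(\Theta\mu)}^2 .
\]
Thus $\|P\|_{S^{n,\infty}}\leq C_n\|\nabla b\|_{L^n(\Theta\mu)}$. Lemma \ref{formula} now reads
\[
T=\int_0^\infty e^{-t\vec\Lambda}\,P\,\Lambda e^{-t\Lambda}\,dt+R\int_0^\infty\Lambda e^{-t\Lambda}\,P^*R\,e^{-t\Lambda}\,dt .
\]
The integrals are double operator integrals with symbols $y/(x+y)$ and $x/(x+y)$. These are monotone functions of $y/x$, and hence averages of triangular truncations. By Macaev's theorem \cite{BS} they are bounded on $S^p$ for $1<p<\infty$, and by interpolation on $S^{n,\infty}$. This proves \eqref{cwikel}. The $n$th roots of both sides of \eqref{weyl} are therefore continuous in $\|\nabla b\|_{L^n(\Theta\mu)}$, which gives the last assertion.\qed

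\section{Appendix}

\subsection*{Ricci curvature bounded below}
Let $X$ be an $\mathrm{RCD}(K,N)$ space, $N<\infty$, of essential dimension $n\geq2$. For each $\eps>0$, it is almost covered by Borel sets that admit $(1+\eps)$-bi-Lipschitz maps $f$ into $\R^n$ and on which $\mu$ is equivalent to $\mathcal H^n$ \cite{MN,KM,BrS}. For Lipschitz functions, $|\nabla u|$ is almost everywhere the pointwise Lipschitz constant \cite{Ch}. At density points we therefore have $(1+\eps)^{-1}|\xi|\leq|\xi\cdot\nabla f|\leq(1+\eps)|\xi|$.

Since $f$ is injective, these sets decompose into sheets. By Lemma \ref{area}, $X=\rec$, and $\vol$ is $\mathcal H^n$ restricted to a set of full $\mu$-measure on which the two measures are equivalent. So, locally in measure, the critical index is the essential dimension.

For $t\leq1$ we have $p_t(x)\leq C/\mu(B(x,\sqrt t))$ \cite{St}. Hence (A) holds on compact spaces where $r^n/\mu(B(x,r))$, $0<r\leq1$, is uniformly integrable. This is the kind of condition used for the Laplacian in \cite{AHT}. In particular, \eqref{weyl} holds with $\vol=\mathcal H^n$ on all compact noncollapsed RCD spaces, including compact Alexandrov spaces.

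\subsection*{Manifolds and the Bessel operator}
On a complete $n$-manifold with $n\geq3$, the Sobolev inequality $\|u\|_{2n/(n-2)}\leq C\|\nabla u\|_2$ implies that $\Theta$ is bounded. So (B) holds on Cartan--Hadamard manifolds and on complete minimal submanifolds of Euclidean space. It also holds for every measurable metric uniformly equivalent to one of these.

For the Bessel measure $x_n^{2a}dx$, $a>0$, the heat kernel bound in \cite{FLLX} gives $\Theta\,d\mu\leq C\,dx$, while $\vol$ is Lebesgue measure. This explains why $a$ affects neither the cut-off in \cite{FLLX} nor the measure in the Weyl law of \cite{FLSZ}.

\subsection*{The localization is necessary}
Let $X$ be the disjoint union of the flat tori $\mathbb T\times(\eps_j\mathbb T)^{n-1}$ with $\sum_j\eps_j^{n-1}<\infty$, and let $b=\cos x_1$. Then $X=\rec$, the function $b$ is a Lipschitz symbol, and $W(b,X)<\infty$. On each torus, $[R,b]$ acts on functions of $x_1$ as the same nonzero Hilbert transform commutator. So $[R,b]$ is not compact, and Theorem \ref{main}(ii) fails for $E=X$.

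\begin{thebibliography}{99}
\bibitem{Al} W.K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, \emph{Proc. Sympos. Pure Math.} 44 (1986).
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below, \emph{Duke Math. J.} 163 (2014).
\bibitem{AHT} L. Ambrosio, S. Honda and D. Tewodrose, Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^*(K,N)$ spaces, \emph{Ann. Global Anal. Geom.} 53 (2018).
\bibitem{BW} D. Bate and J. Weigt, Alberti representations and rectifiability of metric spaces, arXiv:2501.02948.
\bibitem{BS} M.Sh. Birman and M. Solomyak, Double operator integrals in a Hilbert space, \emph{Integral Equations Operator Theory} 47 (2003).
\bibitem{BH} N. Bouleau and F. Hirsch, \emph{Dirichlet forms and analysis on Wiener space}, de Gruyter, 1991.
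\bibitem{BrS} E. Bru\`e and D. Semola, Constancy of the dimension for $\mathrm{RCD}(K,N)$ spaces via regularity of Lagrangian flows, \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{Ch} J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem{CS} F. Cipriani and J.-L. Sauvageot, Fredholm modules on p.c.f. self-similar fractals and their conformal geometry, \emph{Comm. Math. Phys.} 286 (2009).
\bibitem{CM} T.H. Colding and W.P. Minicozzi II, Harmonic functions on manifolds, \emph{Ann. of Math.} 146 (1997).
\bibitem{Co} A. Connes, \emph{Noncommutative geometry}, Academic Press, 1994.
\bibitem{CST} A. Connes, D. Sullivan and N. Teleman, Quasiconformal mappings, operators on Hilbert space, and local formulae for characteristic classes, \emph{Topology} 33 (1994).
\bibitem{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016).
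\bibitem{EM} S. Eriksson-Bique and M. Murugan, On the energy image density conjecture of Bouleau and Hirsch, arXiv:2510.13659.
\bibitem{FLLX} Z. Fan, M. Lacey, J. Li and X. Xiong, Schatten--Lorentz characterization of Riesz transform commutator associated with Bessel operators, arXiv:2403.08249.
\bibitem{FLSZ} Z. Fan, J. Li, F. Sukochev and D. Zanin, Spectral asymptotic formula of Bessel--Riesz commutator, arXiv:2411.14928.
\bibitem{Fr} R.L. Frank, Cwikel's theorem and the CLR inequality, \emph{J. Spectr. Theory} 4 (2014).
\bibitem{FSZ} R.L. Frank, F. Sukochev and D. Zanin, Asymptotics of singular values for quantum derivatives, \emph{Trans. Amer. Math. Soc.} 376 (2023).
\bibitem{Hi} M. Hino, Energy measures and indices of Dirichlet forms, with applications to derivatives on some fractals, \emph{Proc. Lond. Math. Soc.} 100 (2010).
\bibitem{H1} T. Hyt\"onen, Schatten properties of commutators on metric spaces, arXiv:2411.02613.
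\bibitem{H2} T. Hyt\"onen, $A_\infty$-invariance of oscillatory norms, and Schatten characterisations of commutators, arXiv:2604.22474.
\bibitem{H3} T. Hyt\"onen, Rough spectral asymptotics for commutators of general singular integrals, arXiv:2609.30961.
\bibitem{JW} S. Janson and T.H. Wolff, Schatten classes and commutators of singular integral operators, \emph{Ark. Mat.} 20 (1982).
\bibitem{KM} M. Kell and A. Mondino, On the volume measure of non-smooth spaces with Ricci curvature bounded below, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 18 (2018).
\bibitem{LMSZ} S. Lord, E. McDonald, F. Sukochev and D. Zanin, Quantum differentiability of essentially bounded functions on Euclidean space, \emph{J. Funct. Anal.} 273 (2017).
\bibitem{MN} A. Mondino and A. Naber, Structure theory of metric measure spaces with lower Ricci curvature bounds, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{RS} R. Rochberg and S. Semmes, Nearly weakly orthonormal sequences, singular value estimates, and Calder\'on--Zygmund operators, \emph{J. Funct. Anal.} 86 (1989).
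\bibitem{St} K.-T. Sturm, Analysis on local Dirichlet spaces II, \emph{Osaka J. Math.} 32 (1995).
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
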